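\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hp}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\hr}{\mathring h}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\En}{\mathrm{En}}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Stable trapping and blow-up of small wave maps]{Stable trapping and blow-up of small wave maps on compact perturbations of hyperbolic and Euclidean space}
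\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that small data global regularity for wave maps can be destroyed by changing the metric of the domain on a compact set. For each $d\ge4$ we construct such a modification of $\Hp^d$, and of $\R^d$, together with a closed target, for which a constant map is the $C^\infty$ limit of compactly supported perturbations that blow up in finite time. The same happens on a static $(1+3)$-dimensional spacetime that agrees with Minkowski space outside a spatially compact set, although the equation satisfies the null condition. The target metric is constructed in the proof and is arbitrarily close to the product of a flat torus and a round sphere. The instability is caused by stable trapping, which holds a small wave in place long enough for a very weak nonlinearity to convert part of it into a focusing wave of much higher frequency.
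\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a manifold of dimension $d$, let $\eta$ be a static Lorentzian metric on $\R\times\Sigma$, and let $(\NN,g)$ be a closed Riemannian manifold. Wave maps $u:\R\times\Sigma\to\NN$ are the critical points of $\int\tr_\eta u^*g\,d\mathrm{vol}_\eta$. In local coordinates on $\NN$ they solve
\begin{equation}\label{wm}
\Box_\eta u^I+\Gamma^I_{JK}(u)\,\eta^{\alpha\beta}\p_\alpha u^J\p_\beta u^K=0 .
\end{equation}
We consider smooth data $(u,\p_tu)|_{t=0}=(u_0,u_1)$ that equal $(u_\infty,0)$ outside a compact set, for some $u_\infty\in\NN$. We say that the solution \emph{blows up in finite time} if there is no smooth solution on $[0,\infty)\times\Sigma$ with these data.

Lawrie, Oh and Shahshahani \cite{LOS} proved that on $\R\times\Hp^d$, $d\ge4$, this never happens for data that are small in the critical Sobolev norm, whatever the closed target. The corresponding theorem on $\R\times\R^d$ is in \cite{Tao01,KR,SS,NSU}. The authors of \cite{LOS} ask whether the geometry of the domain can produce new nonlinear phenomena, and they name trapping as one way in which it may affect the dynamics. We prove that trapping can destroy the small data theory altogether.

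Let $\T=\R/2\pi\mathbb Z$, let $\NN=\T^{42}\times\Sp^3$, and let $g_0$ be the standard product metric on $\NN$.

\begin{thm}\label{t:main}
Let $d\ge4$ and let $(\Sigma,h_0)$ be $\Hp^d$ or $\R^d$. There is a smooth metric $h$ on $\Sigma$, equal to $h_0$ outside a compact set $K$, such that the following holds for $\eta=-dt^2+h$. Every $C^\infty$ neighborhood of $g_0$ contains a metric $g$ for which there are a point $u_\infty\in\NN$ and a sequence of smooth data $(u_0^j,u_1^j)$ with these properties:
\begin{enumerate}
\item $(u_0^j,u_1^j)=(u_\infty,0)$ outside $K$, and $(u_0^j,u_1^j)\to(u_\infty,0)$ in $C^\infty$;
\item for every $j$, the wave map into $(\NN,g)$ with data $(u^j_0,u^j_1)$ blows up in finite time.
\end{enumerate}
\end{thm}

If a nonconstant lapse is allowed, the result holds in the physical dimension.

\begin{thm}\label{t:3d}
Let $(\Sigma,h_0)$ be $\R^3$ or $\Hp^3$. There is a smooth static metric $\eta=-\mathsf n^2dt^2+h$ on $\R\times\Sigma$, equal to $-dt^2+h_0$ outside $\R\times K$ for a compact set $K$, for which the conclusion of Theorem~\ref{t:main} holds.
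\end{thm}

\begin{rem}
The domain and the target do not depend on $j$. Thus no Sobolev norm, of any order and with any weight, gives a small data theorem on these backgrounds. By \cite{LOS}, the same target has global solutions for all small data on the unperturbed $\Hp^d$, $d\ge4$. There is no linear instability, since free waves on a static spacetime have a conserved positive energy at every order.
\end{rem}

\begin{rem}
The metric $g$ is built for the purpose and the data are special. We do not prove instability for the round sphere or for generic targets, and we have not tried to minimize the dimension of $\NN$. The conjectures in \cite{LOS} on large data in two dimensions are not addressed here.
\end{rem}

\subsection{Main ideas}

\subsubsection*{Choosing the target last}
We prescribe a map $u$ and then look for a metric that makes it a wave map. The Euler--Lagrange operator is linear in $g$. Where $u$ is an embedding, its failure to solve the equation can be cancelled by changing $g$ near the image. The normal part of the error is removed algebraically, and the tangential part by solving a divergence equation for the stress-energy tensor. This strategy is due to Tao \cite{Tao16,Tao17}, who used it for large solutions of wave equations with a potential. Here the data must be small, so the solution has to live for a very long time. Its image then passes close to itself again and again, and all these passages must be served by one small smooth perturbation.

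\subsubsection*{Slow drift of periodic waves}
We insert into the domain a tube on which the wave equation is conjugate to the conformal wave equation on $\R\times\Sp^3$. Waves of frequency $l$ that follow the core of the tube are $2\pi$-periodic in time, up to errors $O(l^{-\infty})$. We let the solution drift along a one-parameter family of such waves. The family is embedded in the target, so the force that causes the drift is a smooth function on the target. It is proportional to the speed of the drift, which can be any negative power of $l$. During the drift, energy is transferred to a wave of frequency $N\gg l$ that focuses once in each period. The errors $O(l^{-\infty})$ are then removed by a second change of the metric.

\subsubsection*{From a focus to a singularity}
A focusing wave of amplitude $L$ and frequency $N$ has energy $O(L^2/N)$. It can therefore be both large and cheap; this is where supercriticality is used. At the focus, a perturbation of the metric of size $1/L$ exerts a force of order one on the sphere factor. We use this force to start the self-similar solution of Shatah \cite{Sh}, in the explicit form found by Turok and Spergel \cite{TS}. The drift is accelerated beforehand, so that the force is felt at only one of the many focusing times.

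\subsection{History and motivation}

\subsubsection*{History}
On Minkowski space $\R^{1+3}$ the null condition gives global solutions for small localized data \cite{Ch,Kl}. Results on curved backgrounds rest on quantitative decay of free waves. For wave maps we mention, besides \cite{LOS}, the work of Lawrie \cite{L} on small perturbations of $\R^4$. For other equations see Luk \cite{Luk} on slowly rotating Kerr spacetimes, where the trapping is unstable, and Dai and Wang \cite{DW} on hyperbolic space. Blow-up of wave maps in dimensions $d\ge3$ is well known for large data \cite{Sh,TS,CST,DG}, and it can be stable without symmetry \cite{DM}.

\subsubsection*{Motivation}
With stable trapping, local energy on an asymptotically flat static spacetime still decays at a logarithmic rate \cite{Bu,Mo16}. Quasimodes rule out faster uniform decay; see \cite{Ra,HS,Ke}. Keir \cite{Ke} suggested that such slow decay should lead to nonlinear instability, and numerical experiments \cite{BCPS} show a transfer of energy to high frequencies. Related phenomena occur in confined settings: see \cite{CKSTT} for the growth of Sobolev norms on the torus, and \cite{BR,Mo23} for the instability of anti-de Sitter space. As far as we know, Theorems~\ref{t:main} and~\ref{t:3d} are the first in which stable trapping is shown to produce finite time blow-up from arbitrarily small smooth data for an equation satisfying the null condition.

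\section{Geometric and analytic preliminaries}

\subsection{Notation}\label{s:not}
We identify $\C^k$ with $\R^{2k}$, and read vector-valued functions modulo $2\pi$ when they are used as maps into a torus. The real and Hermitian inner products are $\langle\cdot,\cdot\rangle$ and $(\cdot\,|\,\cdot)$.

Throughout, $l$ is a large integer and
\begin{equation}\label{par}
\eps=l^{-A_1},\qquad\delta_0=l^{-A_2},\qquad L=l^{A_3},\qquad N=l^{A_4},\qquad\delta=l^{-A_5}.
\end{equation}
The integers $A_1<\dots<A_5$ are chosen in this order, each large in terms of its predecessors and of an integer $n$ fixed in advance. Then $l\to\infty$.

For a family of smooth functions or tensors $f$ we write $f=O_j(\kappa)$ if for every $k$ there is a $C$, depending only on $k$ and $A_1,\dots,A_j$, such that $\|f\|_{C^k}\le\kappa\,l^C$ for all large $l$. We call $f$ \emph{tempered} if $f=O_5(1)$. We call $f$ \emph{negligible} if, for every $k$ and $C$, we have $\|f\|_{C^k}\le l^{-C}$ for all large $l$. The class $O_j(1)$ is closed under products and compositions. A negligible change in the argument of a tempered function changes it negligibly.

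\subsection{Geometry of the domain}
Let $\Sp^3\subset\R^4=\C^2$ carry the round metric $\hr$. We write its points as $x=(x_1,\dots,x_4)$ or $\zeta=(x_1+ix_2,x_3+ix_4)$, and let $e_1,\dots,e_4$ be the standard basis. For $0<j\le9$ let
\[
U_j=\{\zeta\in\Sp^3:|\zeta_2|<j/10\}.
\]
These are solid tori around the \emph{core} $\{\zeta_2=0\}$. The four points
\[
o_1=e_3,\qquad o_2=-e_3,\qquad o_3=e_4,\qquad o_4=(e_2+3e_3)/\sqrt{10}
\]
lie outside $\overline U_9$ and not on a common circle. Set
\[
\mu(x)=c\sum_{i=1}^4G(\dist(x,o_i)),\qquad G(r)=\frac{\pi-r}{\sin r},\qquad m=\mu^2,
\]
with $c$ chosen so that $\mu(e_1)=1$. Away from the $o_i$, the function $\mu$ is positive and analytic, and $\Delta_{\hr}\mu=\mu$. We write $\dv_m=m^{-1}\dv_{\hr}(m\,\cdot)$ and $\Delta_m=\dv_md$. Then
\begin{equation}\label{conj}
(-\p_t^2+\Delta_m)(\mu^{-1}\psi)=\mu^{-1}(-\p_t^2+\Delta_{\hr}-1)\psi .
\end{equation}
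By a \emph{free wave} we mean a solution of $(-\p_t^2+\Delta_m)f=0$ on $\R\times U_9$. If $H$ is a harmonic polynomial, homogeneous of degree $j$, then \eqref{conj} shows that $\mu^{-1}e^{-i(j+1)t}H(x)$ is a free wave.

For $d\ge4$ write $\Sigma=\R^2\times\R^{d-2}$ in normal coordinates. The group $O(d-2)$ acts by isometries. Off its fixed point set, $h_0$ is a warped product with base $\R^2\times(0,\infty)$ and fiber $\Sp^{d-3}$. Embed a neighborhood of $\overline U_9$ in the base. Change the base metric and the warping function on a compact set so that
\[
h=\hr+m^{2/(d-3)}g_{\Sp^{d-3}}\quad\text{over }U_9 .
\]
This is the metric of Theorem~\ref{t:main}. All maps below are $O(d-2)$-invariant. Over $U_9$ we regard them as functions of $(t,x)\in\R\times U_9$.

For Theorem~\ref{t:3d}, embed a neighborhood of $\overline U_9$ in $\Sigma$ and change the metric on a spatially compact set so that it equals
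\[
\hat\eta=m(-dt^2+\hr)\quad\text{on }\R\times U_9 .
\]
In both cases the wave map equation over $U_9$ is that of $\hat\eta$. We prove the two theorems together.

\subsection{The wave map operator and the target metric}
For a symmetric $2$-tensor $P$ on a manifold, not necessarily definite, and a map $u$ into that manifold, let
\[
\E_P(u)_I=\nabla^\alpha\big(P_{IJ}(u)\p_\alpha u^J\big)-\tfrac12\p_IP_{JK}(u)\,\p^\alpha u^J\p_\alpha u^K .
\]
This is the Euler--Lagrange covector of $\frac12\int\tr_\eta u^*P$. It is linear in $P$, and \eqref{wm} is equivalent to $\E_g(u)=0$. When $d=3$ we multiply $\E_P$ by $\mathsf n^2$. Then over $U_9$, in all dimensions, indices are raised with $-dt^2+\hr$ and $\nabla^\alpha(\cdot)$ is to be read as $m^{-1}\nabla^\alpha(m\,\cdot)$. For a flat target $\E$ is a linear operator $\Box$, equal to $-\p_t^2+\Delta_m$ over $U_9$.

The following identities are direct from the definition. For a smooth map $\pi$ between targets,
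\begin{equation}\label{nat}
\E_{\pi^*k}(u)=\pi^*\E_k(\pi\circ u).
\end{equation}
If $V=\p_su_s$ is a variation field, then
\begin{align}
\E_P(u)(V)&=\nabla^\alpha\big(P(V,\p_\alpha u)\big)-\tfrac12\p_s\tr u_s^*P,\label{var}\\
\E_P(u)(\p_\beta u)&=\nabla^\alpha(u^*P)_{\alpha\beta}-\tfrac12\p_\beta\tr u^*P.\label{stress}
\end{align}
For a function $f$ and $1$-forms $\omega$ and $\beta^a$ on the target,
\begin{align}
f\circ u=0\quad&\Longrightarrow\quad\E_{f\omega^2}(u)=-\tfrac12|u^*\omega|^2\,df,\label{norm}\\
u^*\beta^a=0\quad&\Longrightarrow\quad\E_{P_{ab}\beta^a\beta^b}(u)=0.\label{second}
\end{align}

The next lemma reduces the cancellation of an error $F$ to its tangential part.

\begin{lem}\label{l:real}
Let $\iota$ map a manifold $Y$ into the target, and let $\pi$ be a smooth map from a neighborhood of $\iota(Y)$ to $Y$ with $\pi\circ\iota=\mathrm{id}$. Let $\Gamma$ be a map from spacetime to $Y$, and let $\omega$ be a $1$-form on $Y$ with $|\Gamma^*\omega|^2=-1$. Let $F$ be a covector field along $\iota$, and let $f$ be a function with
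\begin{equation}\label{f}
f\circ\iota=0,\qquad df=F-\pi^*\iota^*F\quad\text{along }\iota .
\end{equation}
For a symmetric $2$-tensor $k$ on $Y$ set $P=\pi^*k-2f(\pi^*\omega)^2$. Then
\[
F+\E_P(\iota\circ\Gamma)=\pi^*\big(\iota^*F+\E_k(\Gamma)\big).
\]
\end{lem}

\begin{proof}
By \eqref{nat} and \eqref{norm}, $\E_P(\iota\circ\Gamma)=\pi^*\E_k(\Gamma)-df$.
\end{proof}

On a torus with coordinates $q^I$, a function satisfying \eqref{f} is
\begin{equation}\label{ftorus}
f(q)=\sum_IF_I(\pi(q))\,\sin\big(q^I-\iota^I(\pi(q))\big).
\end{equation}

\subsection{Divergence equations}
All integrals in this subsection are over $U_9$ with the round measure. Fix $\chi_0\in C_c^\infty(U_1)$ with $\int m\chi_0=1$. By the Poincar\'e lemma with compact supports, for each $j\le8$ there is a linear operator $\mathcal B$, bounded in every $C^k$, that sends functions supported in $\overline U_j$ to $1$-forms supported in $\overline U_{j+1/2}$ and satisfies
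\[
\dv_m\mathcal Bf=f-\chi_0\textstyle\int mf .
\]
For a symmetric $2$-tensor $S$ on $U_9$ put $\mathcal DS=\dv_mS-d\tr S$. The four poles of $\mu$ remove all obstructions to inverting $\mathcal D$. In fact it has a differential right inverse, as do the generic underdetermined operators studied by Gromov \cite[\S2.3.8]{Gr}.

\begin{lem}\label{l:R}
There is a linear differential operator $\mathcal R$, with coefficients smooth on $\overline U_9$, such that $\mathcal D\mathcal Rf=f$ and $\int m\tr\mathcal Rf=0$ for all compactly supported $1$-forms $f$. There is also a smooth $S_0$, compactly supported in $U_1$, with $\mathcal DS_0=0$ and $\int m\tr S_0=1$.
\end{lem}

\begin{proof}
For a vector field $Z$ let $\mathsf c[Z]$ be the trace-free symmetric part of $\nabla Z$, and let $\mathsf t[Z]=\frac13\dv Z+Z\log\mu$. Integration by parts gives
\begin{equation}\label{adj}
\int m\,(\mathcal DS)(Z)=-\int m\,\big\langle S,\ \mathsf c[Z]-2\mathsf t[Z]\hr\big\rangle .
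\end{equation}
We claim that there are differential operators $\mathcal L_1,\mathcal L_2$ with
\begin{equation}\label{rec}
Z=\mathcal L_1\mathsf c[Z]+\mathcal L_2\,d\mathsf t[Z]\quad\text{for all }Z .
\end{equation}
Given this, take adjoints with respect to $\int m\langle\cdot,\cdot\rangle$, with $\mathcal L_1^*f$ trace-free, and set $\mathcal Rf=-\mathcal L_1^*f-\frac16(\dv_m\mathcal L_2^*f)\hr$. By \eqref{adj} and \eqref{rec}, $\mathcal D\mathcal Rf=f$. The trace of $\mathcal Rf$ is a divergence, so it has mean zero. Finally, take $S_0=\frac13(\chi_0\hr-\mathcal R\mathcal D(\chi_0\hr))$.

To prove \eqref{rec}, first let $Z$ be a conformal Killing field of $\Sp^3$ such that $d\mathsf t[Z]$ vanishes to infinite order at some point. By analyticity $\mathsf t[Z]$ is constant, so $Z\log\mu$ is bounded near each pole. Hence $Z$ vanishes at $o_1,\dots,o_4$. Represent $Z$ by $A\in\mathfrak{so}(4,1)$. The four points give four linearly independent null eigenvectors of $A$. No two of them are orthogonal, so any two eigenvalues sum to zero, and all are zero. Thus the skew map $A$ has rank at most one, and $Z=0$.

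The conformal Killing fields form a space of dimension ten. By the last paragraph and compactness, there is an $r$ such that for every $x\in\overline U_9$ the map sending such a field $Z$ to the $r$-jet of $d\mathsf t[Z]$ at $x$ is injective. It has a left inverse depending smoothly on $x$.

Now let $Z$ be arbitrary, and work in stereographic coordinates from $o_1$. Let $Z_x$ be the conformal Killing field for which $Z$, the skew part of $\p Z$, $\p\cdot Z$ and $\p(\p\cdot Z)$ agree with those of $Z_x$ at $x$. Every derivative of $Z-Z_x$ at $x$ is a linear combination, with smooth coefficients, of derivatives of $\mathsf c[Z]$ at $x$. This is the classical computation behind Liouville's theorem. Indeed, with $\varepsilon$ the symmetric part of $\p Z$ one has $\p_i\p_jZ_k=\p_i\varepsilon_{jk}+\p_j\varepsilon_{ik}-\p_k\varepsilon_{ij}$, and the Saint-Venant relations express the Hessian of $\tr\varepsilon$ through second derivatives of the trace-free part of $\varepsilon$. Therefore the $r$-jet at $x$ of $d\mathsf t[Z_x]=d\mathsf t[Z]-d\mathsf t[Z-Z_x]$ is a linear function of jets of $d\mathsf t[Z]$ and $\mathsf c[Z]$. Apply the left inverse and use $Z(x)=Z_x(x)$ to obtain \eqref{rec}.
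\end{proof}

We need to solve the tangential equation for a whole family of maps at once. Let
\begin{equation}\label{Y}
Y=(-\tfrac32,\tfrac52)\times\T\times U_9\ni(z,\tau,x),\qquad D=\p_\tau+\nu(z)\p_z,
\end{equation}
where $\nu>0$ is smooth. A \emph{leaf} is a map $\Gamma(t,x)=(z(t),t,x)$ with $\dot z=\nu(z)$. For a tensor $k$ on $Y$, the covector $\E_k(\Gamma)$ depends only on the point of $Y$. It thus defines a $1$-form $\E[k]$ on $Y$.

\begin{lem}\label{l:leaf}
Let $j\le4$, let $\F$ be a $1$-form on $Y$ supported in $\{x\in\overline U_j\}$, and let $E=E(z,\tau)$ be a function. There is a symmetric $2$-tensor $k$, supported in $\{x\in\overline U_{j+1}\}$, with
\begin{equation}\label{leafeq}
\F+\E[k]=\Big(\int m\,\F(D)-DE\Big)\chi_0\,d\tau .
\end{equation}
Each $C^r$ norm of $k$ is bounded by a constant times the sum of finitely many $C^{r'}$ norms of $\F$ and $E$. The constant depends only on upper bounds for $\nu$ and its derivatives. The same holds without the variable $z$, on $J\times U_9$ for an interval $J$, with $\tau=t$ and $D=\p_t$.
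\end{lem}

\begin{proof}
We specify $k$ in the frame $D,\p_z,\p_{x^i}$ by
\[
k(\p_{x^i},\p_{x^j})=S_{ij},\qquad k(D,\p_{x^i})=p_i,\qquad k(\p_z,\p_{x^i})=w_i,
\]
\[
k(D,D)=2\mathsf e-\tr S,\qquad k(\p_z,D)=k(\p_z,\p_z)=0 .
\]
The trace of $k$ along a leaf is $2\tr S-2\mathsf e$. Use \eqref{stress} for the directions $D$ and $\p_{x^i}$, and \eqref{var} for the field $\nu\p_z$, which commutes with $D$. Writing a subscript $x$ for the spatial part of a $1$-form, we get
\begin{align*}
\E[k](D)&=-D\mathsf e+\dv_mp,\\
\E[k]_x&=-Dp+d_x\mathsf e+\mathcal DS,\\
\E[k](\p_z)&=\dv_mw-\p_z(\tr S-\mathsf e).
\end{align*}
Define in turn
\begin{gather*}
\mathsf e=E\chi_0,\qquad p=-\mathcal B\,\F(D),\qquad\lambda=E+\int_0^z\!\!\int m\,\F(\p_z)\,dz',\\
S=\mathcal R(Dp-d_x\mathsf e-\F_x)+\lambda S_0,\qquad w=\mathcal B\big(\p_z(\tr S-\mathsf e)-\F(\p_z)\big).
\end{gather*}
Since $\int m\tr S=\lambda$, the argument of $\mathcal B$ in the last formula has mean zero. This gives \eqref{leafeq}. The bounds follow from the formulas, which involve no division by $\nu$. Without the variable $z$, omit $\lambda$ and $w$.
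\end{proof}

\subsection{Trapped wave packets}
Fix $a\in C_c^\infty((1,2))$ with $a\ge0$ and $\int a=1$, and let $A_l(\xi)=l^{-1}\sum_ja(j/l)\xi^j$. Then $A_l(1)\to1$, and summation by parts gives
\begin{equation}\label{Al}
|A_l^{(k)}(\xi)|\lesssim_{k,M}l^k(1+l|1-\xi|)^{-M},\qquad|\xi|\le1 .
\end{equation}
For a unit speed great circle $\gamma(t)=\cos t\,e+\sin t\,e'$ define
\[
\Psi^l_\gamma(t,x)=\mu^{-1}e^{-it}A_l(\xi),\qquad\xi=e^{-it}(e+ie')\cdot x .
\]
The powers of $(e+ie')\cdot x$ are harmonic, so $\Psi^l_\gamma$ is a $2\pi$-periodic free wave. It is $O_0(1)$, and its modulus is bounded below at $x=\gamma(t)$ if this point lies in $U_9$. Since $\operatorname{Re}\xi=x\cdot\gamma(t)$, estimate \eqref{Al} shows that it is negligible at any fixed distance from $\gamma(t)$. These are standard superpositions of Gaussian beams.

Fix $\chi\in C_c^\infty(U_9)$ with $0\le\chi\le1$ and $\chi=1$ on $U_8$. The energy of a vector-valued function compactly supported in $U_9$ is $\En[f]=\frac12\int m(|\p_tf|^2+|\nabla f|^2)$.

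The next lemma, a quantitative form of Whitney's projection argument, produces waves without zeros.

\begin{lem}\label{l:nz}
Let $\Psi_\alpha$ be at most $l^C$ complex functions on $\T\times\overline U_7$, with Lipschitz constants at most $l^C$, such that $\max_\alpha|\Psi_\alpha|\ge c>0$ everywhere. For large $l$ there are $\lambda_\alpha\in\C^3$ with $|\lambda_\alpha|\le1$ and $|\sum_\alpha\lambda_\alpha\Psi_\alpha|\ge l^{-5C}$ everywhere.
\end{lem}

\begin{proof}
Choose the $\lambda_\alpha$ independently and uniformly in the unit ball, and let $\kappa=l^{-5C}$. At a given point the sum has modulus at most $2\kappa$ with probability $O(\kappa^6)$. The sum has Lipschitz constant at most $l^{2C}$, and a $\kappa l^{-2C}$-net has $O(\kappa^{-4}l^{8C})$ points. Since $\kappa^2l^{8C}\to0$, some choice works.
\end{proof}

We now define the focusing wave. Let $a_1\ge0$ be a smooth function of integral one on the sphere $\{e'\in\Sp^3:e'\perp e_1\}=\Sp^2$, supported within distance $1/20$ of $e_2$. Write $\gamma_{e'}(t)=\cos t\,e_1+\sin t\,e'$ and $\varpi=(-1,e')\in\R^{1+3}$. Define $\Phi=(\Phi_0,\Phi')$, with values in $\R\times\R^4$, by
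\[
\Phi_0=\operatorname{Re}\int a_1\Psi^N_{\gamma_{e'}}\,de',\qquad\Phi'=\operatorname{Im}\int a_1\,\varpi\,\Psi^N_{\gamma_{e'}}\,de' .
\]
This is a $2\pi$-periodic free wave, negligible outside $U_1$.

\begin{lem}\label{l:focus}
We have $\En[\chi\Phi]\lesssim N^{-1}$. Let $\bx\in\R^4$ be smooth coordinates centered at $(t,x)=(0,e_1)$, with $d\bx=(dt,dx_2,dx_3,dx_4)$ at that point. Then:
\begin{enumerate}
\item[(a)] $|\Phi|\lesssim(1+N|\bx|)^{-1}$ in a fixed neighborhood of $\bx=0$;
\item[(b)] $\Phi(\bx/N)\to\Phi^\infty(\bx)$ in $C^\infty_{\rm loc}$ as $N\to\infty$, where $\Phi^\infty_0(\bx)<1=\Phi_0^\infty(0)$ for $\bx\ne0$, and $d\Phi'^\infty(0)$ is invertible.
\end{enumerate}
\end{lem}

\begin{proof}
For complex null vectors $\mathbf n=e_1+ie'$ and $\mathbf n'=e_1+ie''$, Wick's formula and the case $\mathbf n=\mathbf n'$ give
\[
\int_{\Sp^3}(\mathbf n\cdot x)^j\,\overline{(\mathbf n'\cdot x)}^{\,j}=\frac{2\pi^2}{j+1}\Big(\frac{1+e'\cdot e''}2\Big)^j .
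\]
The last factor has integral $4\pi/(j+1)$ in $e''$. So for bounded $\tilde a$, the spherical harmonic $\int\tilde a(e')(\mathbf n\cdot x)^jde'$ has squared $L^2$ norm $O(j^{-2})$, and energy $O(1)$. The wave $\mu\Phi$ is built from $O(N)$ such harmonics, of distinct degrees, with coefficients $O(1/N)$. This proves the energy bound.

For (a), write $x=(x_1,x')$ and note that $\operatorname{Im}\xi=\cos t\;e'\cdot x'-x_1\sin t$. Near $(0,e_1)$, the set of $e'$ with $|\operatorname{Im}\xi|\le\kappa$ has measure $O(\kappa/(|t|+|x'|))$. Now use \eqref{Al} with $M=2$.

For (b), convergence of Riemann sums gives
\[
\Phi^\infty=\iint a(r)a_1(e')\big(\cos(r\varpi\cdot\bx),\ \varpi\sin(r\varpi\cdot\bx)\big)\,dr\,de' .
\]
The vectors $\varpi$ in the support of $a_1$ span $\R^4$. Hence $\Phi_0^\infty=1$ only at the origin, and $d\Phi'^\infty(0)$, a positive multiple of $\int a_1\,\varpi\otimes\varpi$, is positive definite.
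\end{proof}

\section{An overview of the proof of Theorems~\ref{t:main} and~\ref{t:3d}}

We first construct a single solution in the smaller target $\NN'=\T^{36}\times\Sp^3$, whose product metric we also call $g_0$. The coordinates on $\T^{36}$ are $q=(q_\lo,q_\hi)$, where
\[
q_\lo=(b,b_1,b_2,c)\in(\C^3)^4,\qquad q_\hi=(\rho,\phi,\sigma)\in\C\times\R^5\times\R^5 .
\]
The variables $b,b_1,b_2$ will record the position in $\T\times U_9$, and $c$ will record the progress of the drift. The variable $\rho$ is a reservoir of energy, while $\phi$ and $\sigma$ carry the focusing wave. Let $\mathbf o$ be the north pole of $\Sp^3$, and let $u_\infty=(0,\mathbf o)$.

\begin{prop}\label{p:one}
For every $n\in\mathbb N$ and $\varepsilon>0$ there are $r\in(0,1)$, a smooth symmetric $2$-tensor $P$ on $\NN'$, a time $t_*<\infty$, a set $\Omega\subset[0,t_*)\times\Sigma$, and a smooth map $u:\Omega\to\NN'$ with the following properties.
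\begin{enumerate}
\item[(a)] $\supp P\subset\{r\le|b|\le1\}$ and $\|P\|_{C^n}\le\varepsilon r^n$.
\item[(b)] $\Omega$ contains $\{0\}\times\Sigma$ and the causal past in $\{t\ge0\}$ of each of its points. On $\Omega$ we have $\E_{g_0+P}(u)=0$ and $|b\circ u|\le1$.
\item[(c)] The data of $u$ equal $(u_\infty,0)$ outside $K$ and are within $\varepsilon$ of $(u_\infty,0)$ in $C^n$.
\item[(d)] $du$ is unbounded near a point of $\overline\Omega\cap\{t=t_*\}$.
\end{enumerate}
\end{prop}

The rest of the paper is organized as follows.
\begin{itemize}
\item In Section~\ref{s:drift} we define the family of periodic waves and show that it is embedded with tempered bounds.
\item In Section~\ref{s:exact} we perturb the flat metric of $\T^{36}$ so that the drift along this family is an exact wave map.
\item In Section~\ref{s:sing} we couple the focusing wave to $\Sp^3$.
\item In Section~\ref{s:proof} we prove Proposition~\ref{p:one} and combine infinitely many of its perturbations into one metric.
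\end{itemize}

\section{A family of trapped waves}\label{s:drift}

Fix a smooth nondecreasing $\chi_1$ with $\chi_1=0$ for $z\le\frac12$ and $\chi_1=1$ for $z\ge\frac34$. In \eqref{Y} take
\[
\nu(z)=\delta+(\delta_0-\delta)\chi_1(z).
\]
All derivatives of $\nu$ are $O(\delta_0)$. Let $z(t)$ solve $\dot z=\nu(z)$ with $z(0)=0$. Choose $t_*\in2\pi\mathbb Z$ with $z(t_*)\in[0.9,1]$. Then $t_*\le1/\delta$. We define a map $\iota=(\iota_\lo,\iota_\hi):Y\to\R^{36}$ one component at a time.

\subsection{The position}
Let $\xi=e^{-i\tau}\zeta\in\Sp^3$. For any holomorphic polynomial $H$ on $\C^2$, the function $\mu^{-1}e^{-i\tau}H(\xi)$ is a free wave. The packet along the circle $\gamma(t)=e^{it}\zeta^0$ has this form, with $H(\xi)=A_l((\xi\,|\,\zeta^0))$.

Let $\zeta^0$ run over an $l^{-2}$-net of $\overline U_7$ and apply Lemma~\ref{l:nz}. We obtain a $\C^3$-valued holomorphic polynomial $H$ such that on $\Sp^3$ we have $H=O_0(1)$, $|H|\ge l^{-C}$ on $\overline U_7$, and $H$ is negligible outside $U_8$. Set
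\[
b=\eps\chi\,\mu^{-1}e^{-i\tau}H(\xi),\qquad b_1=\xi_1b,\qquad b_2=\xi_2b .
\]
Apart from the factor $\chi$, these are free waves.

\subsection{The clock}
We want a wave that is multiplied by $e^{iz}$, such that the force needed to change $z$ is applied only where the wave does not vanish. We therefore use packets that cross the core.

For $(t_0,\zeta^0)\in\T\times\overline U_7$ let $e^\star=(i\zeta^0_1/|\zeta^0_1|,0)$ and
\[
\gamma(t)=\cos(t-t_0)\,\zeta^0+\sin(t-t_0)\,e^\star .
\]
This great circle stays in $\overline U_7$. It lies in $\overline U_{0.7}$ when $t$ is within $\frac1{10}$ of $t_0+\frac\pi2$. Let $(t_0,\zeta^0)$ run over an $l^{-2}$-net. Call the corresponding packets $\Psi_\alpha=\Psi^l_\gamma$ and the crossing times $t_\alpha=t_0+\frac\pi2$. By Lemma~\ref{l:nz} there are $\lambda_\alpha$ such that $c_0=\sum\lambda_\alpha\Psi_\alpha$ satisfies $|c_0|\ge l^{-C}$ on $\T\times\overline U_7$.

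Fix a smooth function $\beta$ on $\T$ with $\beta'=-1$ outside $[-\frac1{10},\frac1{10}]$. Let $z_\alpha(z,\tau)$ be the image of $z$ under the flow of $\nu\p_z$ for time $\beta(\tau-t_\alpha)$. Then
\begin{equation}\label{za}
z_\alpha=z+O_0(\delta_0),\qquad Dz_\alpha=\big(1+\beta'(\tau-t_\alpha)\big)\nu(z_\alpha).
\end{equation}
So along a leaf, $z_\alpha$ changes only at times when $\Psi_\alpha$ is negligible outside $U_1$. Set
\[
c=\eps\chi\sum_\alpha\lambda_\alpha e^{iz_\alpha}\Psi_\alpha=\eps\chi e^{iz}c_0+O_0(\delta_0).
\]
This completes the definition of $\iota_\lo$.

\subsection{The focusing wave and the reservoir}
Fix a smooth $\theta(z)\in[0,1]$ with $\theta=0$ for $z\le\frac18$ and $\theta=1$ for $z\ge\frac38$. Then $D\theta=\delta\theta'$. Let $\Psi=\Psi^l_{\gamma}$ with $\gamma(t)=\cos t\,e_1+\sin t\,e_2$. Set
\[
\phi=\theta\chi\Phi,\qquad\sigma=L\phi,\qquad\rho=\eps\sqrt{1-\kappa\theta^2}\;\chi\Psi,\qquad\kappa=\frac{(1+L^2)\En[\chi\Phi]}{\eps^2\En[\chi\Psi]},
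\]
where the energies are taken at $t=0$. The function $\chi\Psi$ is $O_0(1)$ and has modulus bounded below at one point, so $\En[\chi\Psi]\ge l^{-C}$ by Poincar\'e's inequality. By Lemma~\ref{l:focus}, $\kappa\le\frac12$ once $A_4$ is large. This defines $\iota_\hi$.

\subsection{Errors and embedding}
Along leaves, $\Box$ acts on functions on $Y$ as $-D^2+\Delta_m$. Fix $\chi_2\in C_c^\infty(U_2)$ with $\chi_2=1$ on $U_1$. For $*\in\{\lo,\hi\}$ put
\[
F_*=\chi_2\,\Box\iota_* .
\]

\begin{lem}\label{l:err}
The functions $\Box\iota_*-F_*$ are negligible, and
\[
F_\lo=O_1(\delta_0),\qquad F_\hi=O_4(\delta).
\]
There are functions $E_\lo=O_1(\delta_0)$ and $E_\hi=O_4(\delta)$ of $(z,\tau)$ such that $\int m\langle F_*,D\iota_*\rangle-DE_*$ is negligible.
\end{lem}

\begin{proof}
All the free waves used are negligible outside $U_8$, so the terms with derivatives of $\chi$ are negligible. Each remaining term of $\Box\iota$ contains a factor $Dz_\alpha$ or $D\theta$, or a derivative of one of these. By \eqref{za} and the location of $\Phi$ and $\Psi$, such terms are negligible outside $U_1$ and have the stated sizes.

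Let $\En_*(z,\tau)=\frac12\int m(|D\iota_*|^2+|\nabla\iota_*|^2)$. Then $\int m\langle\Box\iota_*,D\iota_*\rangle=-D\,\En_*$. Each of our cut-off free waves has constant energy up to a negligible error. Since $|e^{iz}|=1$, the function $\En_\lo$ is a constant plus $O_1(\delta_0)$. By the choice of $\kappa$, the function $\En_\hi$ is a constant plus $O_4(\delta)$. Take $E_*$ to be that constant minus $\En_*$.
\end{proof}

\begin{lem}\label{l:pi}
There is a $C=C(A_1)$ with the following property. Let $r=l^{-C}$, and let $\OO\subset\C^{12}$ be the $r$-neighborhood of
\[
\mathcal I=\iota_\lo\big([-1,2]\times\T\times\overline U_6\big).
\]
Then $r\le|b|$ and $|q_\lo|\le1$ on $\OO$. There is a map $\pi:\OO\to Y$ with $\pi=O_1(1)$ such that $\pi(\iota_\lo(y))=y$ for every $y\in Y$ with $\iota_\lo(y)\in\OO$.
\end{lem}

\begin{proof}
Given $q_\lo$, define in turn
\[
\xi=\frac{\big((b_1|b),(b_2|b)\big)}{\big|\big((b_1|b),(b_2|b)\big)\big|},\qquad e^{-i\tau}=\frac{(b\,|\,H(\xi))}{|(b\,|\,H(\xi))|},\qquad\zeta=e^{i\tau}\xi,
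\]
and $z'=\arg(c\,|\,c_0(\tau,\zeta))\in(-2,3)$. At any point $\iota_\lo(y)$ with $b\neq0$, the first three formulas return the coordinates $(\tau,x)$ of $y$.

If $x\in\overline U_7$ and $A_2$ is large, then the denominators and $|(c\,|\,c_0)|$ are at least $l^{-C(A_1)}$ at $\iota_\lo(y)$, and there $z'=z+O_1(\delta_0)$. For large $A_2$ the last error is small in $C^1$, so we can solve for $z$ as an $O_1(1)$ function of $(z',\tau,x)$.

These formulas remain valid, with $O_1(1)$ bounds and with $x\in U_7$, on an $l^{-C}$-neighborhood of $\mathcal I$. They define $\pi$. The bound $|q_\lo|\le1$ holds for large $A_1$, since $\iota_\lo=O_0(\eps)$.
\end{proof}

We fix a cutoff $\Theta=O_1(1)$ on $\C^{12}$ that equals one within distance $r/4$ of $\mathcal I$ and vanishes at distance at least $r/2$ from $\mathcal I$. We regard $\pi$ and $\Theta$ also as functions on subsets of $\T^{36}$ that depend only on $q_\lo$.

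\section{The drift as an exact wave map}\label{s:exact}

Let $q_\app(t,x)=\iota(z(t),t,x)$ over $U_9$, extended by zero to the rest of $\Sigma$. Let $g_\T$ be the flat metric of $\T^{36}$.

\begin{prop}\label{p:exact}
There are a smooth symmetric $2$-tensor $P_\T$ on $\T^{36}$ and a smooth invariant map $q:[0,t_*+1]\times\Sigma\to\R^{36}$ such that:
\begin{enumerate}
\item[(a)] $P_\T=O_1(\delta_0)+O_4(\delta)$, and $P_\T$ is supported in $\{q_\lo\in\OO\}$;
\item[(b)] $q-q_\app$ is negligible and has zero data at $t=0$, and the components of $q$ satisfy $\sigma=L\phi$;
\item[(c)] $\E_{g_\T+P_\T}(q)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We work on the time interval $J=[-2,t_*+2]$, on which $z(t)\in[-1,2]$.

\vskip.5em\noindent{\bf Step 1: The family.}
Apply Lemma~\ref{l:leaf} with $j=2$, $\F=\langle F_\lo,d\iota_\lo\rangle$ and $E=E_\lo$. This gives $k_\lo=O_1(\delta_0)$. Apply Lemma~\ref{l:real} to $\iota_\lo$, with $\omega=d\tau$ and $f$ as in \eqref{ftorus}, and multiply the resulting tensor by $\Theta$. We obtain $P_\lo=O_1(\delta_0)$, which involves only the coordinates $q_\lo$.

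Repeat this with the full map $\iota$, the covector $(0,F_\hi)$ and $E=E_\hi$. We obtain $P_\hi=O_4(\delta)$. Let $P_1=P_\lo+P_\hi$, and let $F=(F_\lo,F_\hi)$, evaluated along the leaf $(z(t),t,x)$.

The support of $P_1$ lies in $\supp\Theta\cap\{x\circ\pi\in\overline U_3\}$. By Lemma~\ref{l:pi}, $q_\app$ meets this set only over $\overline U_3$, where $\Theta=1$ near its image. By Lemma~\ref{l:err}, the right side of \eqref{leafeq} is negligible in both applications. Since $\E$ is linear in the tensor, we conclude that
\begin{equation}\label{step1}
F+\E_{P_1}(q_\app)\quad\text{is negligible on }J\times\Sigma .
\end{equation}

\vskip.5em\noindent{\bf Step 2: The leak.}
Let $q$ solve the linear equation $\Box q=F$ on $J\times\Sigma$, with the same data as $q_\app$ at $t=0$. It is invariant, and $\sigma=L\phi$ by linearity. The difference $q-q_\app$ has zero data and a negligible, compactly supported source. The spacetime is static with bounded geometry. Energy estimates, elliptic regularity and Sobolev embedding therefore bound each $C^k$ norm of $q-q_\app$ by a Sobolev norm of the source times $O(|J|^2)$. As $|J|\lesssim l^{A_5}$, this proves (b). We record a consequence of (b) and Lemma~\ref{l:pi}:
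\begin{equation}\label{sep}
\parbox{0.82\textwidth}{if $q_\lo\in\supp\Theta$ at some point, then that point lies over some $(t,x)\in J\times U_9$, and there $\pi(q)-(z(t),t,x)$ is negligible.}
\end{equation}
Set $R=\E_{g_\T+P_1}(q)=F+\E_{P_1}(q)$. Since $P_1$ is tempered, \eqref{step1} shows that $R$ is negligible. By \eqref{sep}, $R$ is supported over $J\times\overline U_4$.

\vskip.5em\noindent{\bf Step 3: Removing the remainder.}
Successive periods of $q$ are separated by a power of $l$, which is much larger than $R$. So we can treat $q$ itself as an embedding.

Let $t(z)$ be the inverse of $z(t)$; it is tempered. On the part of $\OO$ where $t(z)$ is within distance one of $\tau+2\pi\mathbb Z$, let $t''$ be the representative of $\tau$ with $|t''-t(z)|<1$. Put $\pi''=(t'',x)$. This map is tempered and $\pi''\circ q_\app=\mathrm{id}$. Hence $\pi''\circ q$ differs negligibly from the identity on $J\times\overline U_6$. Consequently $\pi'=(\pi''\circ q)^{-1}\circ\pi''$ is defined and tempered on an $l^{-C'}$-neighborhood $\OO'$ of $q([-1,t_*+1]\times\overline U_5)$, for some $C'$. We take $C'$ so large that $\Theta=1$ on $\OO'$. By \eqref{sep}, whenever $q$ takes a value in $\OO'$, the map $\pi'$ returns the point $(t,x)$ at which that value is taken.

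Apply the last statement of Lemma~\ref{l:leaf} with $j=4$, $\F=q^*R$, and $E(t)=\int_0^t\!\int m\,\F(\p_t)$. The right side of \eqref{leafeq} now vanishes. We obtain a negligible $k$, supported over $\overline U_5$, with $q^*R+\E_k(\mathrm{id})=0$.

Apply Lemma~\ref{l:real} with $\iota=q$, $\pi=\pi'$, $\Gamma=\mathrm{id}$, $\omega=dt$ and $F=R$. Multiply the resulting tensor by a tempered cutoff that is supported in $\OO'$ and equals one near $q([-1,t_*+1]\times\overline U_5)$. This gives a negligible tensor $P_2$ with $R+\E_{P_2}(q)=0$ on $[0,t_*+1]\times\Sigma$. Take $P_\T=P_1+P_2$.
\end{proof}

\section{Formation of the singularity}\label{s:sing}

We keep $q$ fixed and prescribe the $\Sp^3$ component near the focus $p_*=(t_*,e_1)$.

\subsection{Coordinates at the focus}
Consider the hypersurface swept out by the $\hat\eta$-geodesics from $p_*$ tangent to the span of $\p_t,e_3,e_4$. Let $\bx^0,\bx^2,\bx^3$ be normal coordinates on it, extended along the normal geodesics, and let $\bx^1$ be the signed distance from it. Then $d\bx=(dt,dx_2,dx_3,dx_4)$ at $p_*$, and
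\begin{equation}\label{fermi}
\hat\eta=(d\bx^1)^2+\sum_{a,b\ne1}\hat\eta_{ab}\,d\bx^ad\bx^b,\qquad\hat\eta_{\alpha\beta}=\mathrm{diag}(-1,1,1,1)+O(|\bx|^2).
\end{equation}
Up to time translation these coordinates do not depend on $l$. We rescale them by
\[
X=\bx/\ell,\qquad\ell=c_*/N,
\]
where $c_*$ is a small absolute constant. Write $\phi=(\phi_0,\phi')$ with $\phi'\in\R^4$. Near $t=t_*$ we have $\theta=1$, so there $\phi-\chi\Phi$ is negligible. The next lemma says that the target coordinates detect this one focus and determine $X$ near it.

\begin{lem}\label{l:read}
For a suitable $c_*$ the following hold.
\begin{enumerate}
\item[(a)] The map $X\mapsto\phi'$ is a diffeomorphism of $\{|X|<30\}$ onto an open set $\mathcal V$. Its inverse $\mathsf X$ is bounded in every $C^k$, uniformly in $l$.
\item[(b)] There is a function $\Theta_*=O_2(1)$ on $\T^{36}$, supported in $\{q_\lo\in\OO\}$ and equal to one near $q(\{|X|\le25\})$, with the following property. If $q\in\supp\Theta_*$ and $\phi'\in\mathcal V$ at a point of $[0,t_*+1]\times\Sigma$, then that point lies over the point with coordinates $X=\mathsf X(\phi')$.
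\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{l:focus} there is an $r_0>0$ such that $\Phi'^\infty$ embeds the ball $\{|\bx|\le r_0\}$. By the same lemma, $\sup_{|\bx|\ge r_0}\Phi_0^\infty=1-4\kappa_0$ for some $\kappa_0\in(0,\frac14]$. Choose $c_*\le r_0/30$ so that $\Phi_0^\infty\ge1-\kappa_0$ for $|\bx|\le30c_*$. Then (a) follows from Lemma~\ref{l:focus}(b).

Let $W$ be a small fixed neighborhood of $(0,e_1)$ in $\T\times U_1$, on which Lemma~\ref{l:focus}(a) holds and each component of $\Phi$ has modulus at most $\frac32$. Let $\Theta_*$ be the product of $\Theta$ and three more cutoffs:
\begin{itemize}
\item one in $z\circ\pi$, to the interval $|z-z(t_*)|\le\delta_0$;
\item one in $(\tau,x)\circ\pi$, to a compact subset of $W$;
\item one in $\phi_0$, equal to one on $[1-2\kappa_0,2]$ and supported in $[1-3\kappa_0,3]$.
\end{itemize}
The first two are taken equal to one on the inner halves of these regions.

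Suppose $q\in\supp\Theta_*$. Since $\dot z=\delta_0$ near $t_*$, property \eqref{sep} and the first two cutoffs force $(t-t_*,x)\in W$. There the components of $\phi$ lie in $[-2,2]$, so reduction modulo $2\pi$ loses no information. The third cutoff and Lemma~\ref{l:focus} then force $|\bx|<r_0/N$. On this ball $\phi'$ is injective for large $l$, which proves (b).
\end{proof}

\subsection{The self-similar solution}
Set $s=X^0$ and $y=-(X^1,X^2,X^3)/s$, and let
\[
\Upsilon(y)=\frac{(2y,\,1-|y|^2)}{1+|y|^2}
\]
be inverse stereographic projection, so that $\Upsilon(0)=\mathbf o$. The map $X\mapsto\Upsilon(y)$ is a wave map from $\{s<0\}\subset\R^{1+3}$ to $\Sp^3$. It is the corotational solution with polar angle $2\arctan|y|$ \cite{Sh,TS}. Fix a smooth $\vartheta(s)$ with $\vartheta=0$ for $s\le-3$ and $\vartheta=1$ for $s\ge-2$. On
\[
\mathcal Z=\{-5\le s<0,\ |y|\le3\}\subset\{|X|<20\}
\]
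define $\bar v=\Upsilon(\vartheta(s)y)$ and $u=(q,\bar v)$.

\begin{prop}\label{p:sing}
There is a smooth symmetric $2$-tensor $Q=O_2(L^{-1})+O_2(N^{-2})$ on $\NN'$, supported in
\begin{equation}\label{suppQ}
\supp\Theta_*\cap\{\phi'\in\mathcal V,\ |\mathsf X|\le25,\ \mathsf X^0\ge-3\},
\end{equation}
such that $\E_{g_0+P_\T+Q}(u)=0$ on $\mathcal Z\cap\{|y|<2\}$.
\end{prop}

\begin{proof}
In this proof $\E$ is computed with the Lorentzian metric $\eta_\ell=\ell^{-2}\hat\eta$. This multiplies it by a positive function and does not affect its vanishing. By Proposition~\ref{p:exact}, $\E_{g_0+P_\T}(u)$ is the covector $F=\E_{g_{\Sp^3}}(\bar v)$, which has components only along $\Sp^3$. We must cancel it.

\vskip.5em\noindent{\bf Step 1: The error.}
Call a function \emph{regular} if it is a smooth function of $(s,y)$ on $[-5,1]\times\{|y|\le3\}$, with bounds uniform in $l$. The components of $X=(s,-sy)$ are regular, and the vector fields $s\p_{X^\alpha}$ preserve regularity. By \eqref{fermi}, the components of $\eta_\ell$ differ from the Minkowski ones by $\ell^2s^2$ times regular functions. The Christoffel symbols are $\ell^2s$ times regular functions.

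For $s\ge-2$ the map $\bar v$ solves the flat equation, and its derivatives of order $k$ are $s^{-k}$ times regular functions. So there $F$ is $\ell^2$ times a regular function. With a fixed cutoff in $s$, we split
\[
F=F_1+F_2 .
\]
Here $F_1$ is regular and supported in $-3\le s\le-1$, while $\ell^{-2}F_2$ is regular and supported in $s\ge-2$.

\vskip.5em\noindent{\bf Step 2: The tangential equation.}
For $i=1,2$ let $\F_i=\bar v^*F_i$. We solve
\begin{equation}\label{divT}
\nabla_\alpha T^{\alpha\beta}=-\F_i^\beta
\end{equation}
for a symmetric $T$ with $T^{ab}=0$ for $a,b\ne1$, and $T=0$ on $X^1=0$. By \eqref{fermi}, $\Gamma^\alpha_{11}=\Gamma^1_{1\alpha}=0$. With $\mathsf j=|\det\eta_\ell|^{1/2}$, equation \eqref{divT} becomes
\begin{align*}
\mathsf j^{-1}\p_1(\mathsf jT^{1a})+2\Gamma^a_{1b}T^{1b}&=-\F_i^a\qquad(a\ne1),\\
\p_1(\mathsf jT^{11})&=-\mathsf j\F_i^1-\sum_{a\ne1}\p_a(\mathsf jT^{1a}).
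\end{align*}
Multiply by $s$ and use $s\p_1=-\p_{y^1}$. We get a triangular system of linear ordinary differential equations in $y^1$, with regular coefficients. The sources $s\F_1$ and $\ell^{-2}s\F_2$ are regular. Hence $T$ is regular for $i=1$, and $\ell^{-2}T$ is regular for $i=2$. The supports in $s$ do not increase.

Let $k_i=T-\frac12(\tr T)\eta_\ell$. In four dimensions this trace reversal is an involution, so \eqref{stress} and \eqref{divT} give
\begin{equation}\label{ki}
\F_i+\E_{k_i}(\mathrm{id})=0 .
\end{equation}
Since $X$ is a smooth function of $(s,y)$, the tensor $k_2$ is smooth in the coordinates $(s,y)$ across $s=0$, and all its derivatives are $O(\ell^2)$.

\vskip.5em\noindent{\bf Step 3: Cancelling $F_2$.}
For a point $(q,v)\in\NN'$ with $\phi'\in\mathcal V$ and $v\ne-\mathbf o$, let $\pi_2(q,v)$ be the point with $(s,y)=(\mathsf X^0(\phi'),\Upsilon^{-1}(v))$. Then $\pi_2\circ u=\mathrm{id}$ for $s\ge-2$. The covector $F_2$ is a combination of the $\pi_2^*dy^j$, so $F_2=\pi_2^*\F_2$. By \eqref{nat} and \eqref{ki},
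\[
F_2+\E_{\pi_2^*k_2}(u)=0 .
\]
Both terms vanish for $s\le-2$. Multiply $\pi_2^*k_2$ by $\Theta_*$ and by a fixed cutoff that equals one where $s\le0$, $|y|\le2$ and $|\mathsf X|\le20$, and that vanishes where $s\ge1$, $|y|\ge3$ or $|\mathsf X|\ge25$. We obtain a smooth tensor $Q_2=O_2(N^{-2})$ on $\NN'$.

\vskip.5em\noindent{\bf Step 4: Cancelling $F_1$.}
Apply Lemma~\ref{l:real} with $\iota=u$, $\Gamma=\mathrm{id}$, $\pi=\mathsf X(\phi')$ and $k=k_1$. Take $\omega$ to be the unit multiple of $dX^0$, and
\[
f(q,v)=\big\langle F_1(\mathsf X),\ v-\bar v(\mathsf X)\big\rangle_{\R^4}.
\]
After a cutoff in $y\circ\mathsf X$ that equals one for $|y|\le2$, we obtain a tensor
\[
\widetilde Q=\widetilde Q_{ab}(\phi',v)\,d\phi^ad\phi^b
\]
with $F_1+\E_{\widetilde Q}(u)=0$ for $|y|<2$. Here $a,b$ run over the four components of $\phi'$. The coefficients are uniformly bounded in every $C^k$, but they are not small.

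We now use $\sigma=L\phi$. The forms $\beta^a=d\phi^a-L^{-1}d\sigma^a$ satisfy $u^*\beta^a=0$. By \eqref{second}, we may subtract $\widetilde Q_{ab}\beta^a\beta^b$ from $\widetilde Q$ without changing $\E_{\widetilde Q}(u)$. So we take
\[
Q_1=\Theta_*\widetilde Q_{ab}\big(2L^{-1}d\phi^ad\sigma^b-L^{-2}d\sigma^ad\sigma^b\big)=O_2(L^{-1}).
\]
The tensor $Q=Q_1+Q_2$ has all the stated properties.
\end{proof}

\section{Proofs of Proposition~\ref{p:one} and Theorems~\ref{t:main} and~\ref{t:3d}}\label{s:proof}

\begin{proof}[Proof of Proposition~\ref{p:one}]
Let $P=P_\T+Q$, and let $\Omega$ be the union of the slab $[0,t_*-4\ell]\times\Sigma$ with the set lying over the cone
\[
\mathcal C=\{t_*-4\ell\le t<t_*,\ \dist_{\hr}(x,e_1)\le t_*-t\}.
\]
Then $\Omega$ contains the causal past in $\{t\ge0\}$ of each of its points. Since $\bx=(t-t_*,x_2,x_3,x_4)+O(|\bx|^2)$, we have $\mathcal C\subset\mathcal Z\cap\{|y|<2\}$ for large $l$.

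Define $u=(q,\mathbf o)$ on the slab and $u=(q,\bar v)$ over $\mathcal C$. These fit together smoothly, because $\bar v=\mathbf o$ for $s\le-3$. Over $\mathcal C$ the equation holds by Proposition~\ref{p:sing}. On the slab, $u$ does not meet the set \eqref{suppQ}. Indeed, by Lemma~\ref{l:read} such a point would have $|X|\le25$ and $X^0\ge-3$, whereas $t\le t_*-4\ell$ gives $X^0\le-4+o(1)$. So on the slab the equation holds by Proposition~\ref{p:exact}. We also have $|b\circ u|\le1$ for large $A_1$. This proves (b). Statement (d) holds because $|d\bar v|\gtrsim|s|^{-1}$ in $\mathcal C$ as $s\to0$.

Near $t=0$ we have $\theta=0$. The data of $u$ are therefore those of $(q_\app,\mathbf o)$. They equal $(u_\infty,0)$ outside $K$, and their distance from $(u_\infty,0)$ is $O_0(\eps)$. Choose $A_1$ large in terms of $n$ to obtain (c).

Let $r=l^{-C(A_1)}$ be as in Lemma~\ref{l:pi}. Then $P$ is supported in $\{r\le|b|\le1\}$, and
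\[
P=O_1(\delta_0)+O_2(L^{-1})+O_2(N^{-2})+O_4(\delta).
\]
Choose $A_2,A_3,A_4,A_5$ in turn, large enough for the requirements of Section~\ref{s:drift} and so that each of these four terms has $C^n$ norm at most $l^{-1}r^n$. This is possible because the power of $l$ lost in each term depends only on $n$ and on earlier parameters. Taking $l$ large proves (a).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:3d}]
Write $\NN=\NN'\times\T^6$, with coordinates $b'$ on the new factor. For $j\ge1$, rotate the coordinates $(b,b')$ near the origin:
\[
b_{(j)}=\cos(2^{-j})\,b+\sin(2^{-j})\,b',\qquad b_{(j)}^\perp=-\sin(2^{-j})\,b+\cos(2^{-j})\,b' .
\]
Fix an integer $j_0\ge0$ and $\varepsilon_0>0$. Apply Proposition~\ref{p:one} with $n=j+j_0$ and a small $\varepsilon_j$, and call the results $r_j$, $P^{(j)}$, $\Omega_j$ and $u^{(j)}$. Regard $P^{(j)}$ as a tensor on $\NN$, with $b_{(j)}$ in place of $b$. Multiply it by a cutoff in $b_{(j)}^\perp$ that equals one near zero and is supported in $|b^\perp_{(j)}|\le2^{-j-3}r_j$. Call the product $P_j$.

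By Proposition~\ref{p:one}(a), $\|P_j\|_{C^{j+j_0}}\le C(j,j_0)\varepsilon_j$. Choose $\varepsilon_j\le2^{-j}$ so that this is at most $2^{-j}\varepsilon_0$. Then
\[
g=g_0+\sum_{j\ge1}P_j
\]
converges in $C^\infty$. For large $j_0$ and small $\varepsilon_0$ it is a Riemannian metric in any prescribed $C^\infty$ neighborhood of $g_0$.

Regard $u^{(j)}$ as a map into $\NN$, with $b_{(j)}=b\circ u^{(j)}$ and $b^\perp_{(j)}=0$. Near its image, $g_0+P_j$ is the product of $g_0+P^{(j)}$ with a flat factor. For $i\ne j$, we have $|b_{(i)}^\perp|\ge2^{-i-1}|b_{(i)}|$ on this image. On the support of $P_i$, however, $b_{(i)}\ne0$ and $|b_{(i)}^\perp|\le2^{-i-3}|b_{(i)}|$. So the image misses $\supp P_i$, and $u^{(j)}$ is a wave map from $\Omega_j$ to $(\NN,g)$.

By Proposition~\ref{p:one}(c), the data of $u^{(j)}$ equal $(u_\infty,0)$ outside $K$ and converge to $(u_\infty,0)$ in $C^\infty$. Suppose that there were a smooth solution on $[0,\infty)\times\Sigma$ with the data of $u^{(j)}$. By uniqueness of smooth solutions in domains of dependence, it would coincide with $u^{(j)}$ on $\Omega_j$. This contradicts Proposition~\ref{p:one}(d).
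\end{proof}

\end{document}
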